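\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Absence of contact for an undamped beam]{Absence of contact in the interaction of a viscous fluid with an undamped elastic beam}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A two-dimensional Navier--Stokes fluid fills the region between a rigid bottom and an elastic beam. It is known that the beam cannot reach the bottom in finite time if its equation contains a viscous damping term. We prove that no damping is needed: contact does not occur for any weak solution of finite energy, either in a periodic channel or in a cavity with clamped ends. In the periodic case the lower bound for the gap is uniform in time. It follows that strong solutions with large data are global and that, without forcing, they relax exponentially to the flat state. The proof extracts the singular part of the viscous force with an explicit test field, built from a regularization of the height $h$ at the variable scale $h^{3/4}$.
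\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
When an elastic wall approaches a rigid one, the viscous fluid between them has to escape through a thin gap, and it resists strongly. This paper asks whether the resistance is always enough to keep the walls apart. We study the standard planar model. The wall is the graph of a function $h(t,x)$, the fluid occupies $\Omega(t)=\{(x,y):0<y<h(t,x)\}$, and
\begin{equation}\label{system}
\begin{cases}
\rho_f(u_t+u\cdot\nabla u)-\operatorname{div}\sigma=f,\quad \operatorname{div}u=0&\mbox{in}~\Omega(t),\\
\rho_s h_{tt}+\alpha h_{xxxx}-\beta h_{xx}-\gamma h_{txx}=F-e_2\cdot\sigma(e_2-h_xe_1)&\mbox{on}~y=h,\\
u=h_te_2&\mbox{on}~y=h,\\
u=0&\mbox{on}~y=0.
\end{cases}
\end{equation}
Here $\sigma=2\mu\D u-pI$, where $\D u$ is the symmetric gradient, $f$ and $F$ are given forces, $\rho_f,\rho_s,\mu,\alpha>0$ and $\beta,\gamma\geq0$. The coefficient $\gamma$ measures the internal damping of the beam. Our main interest is the purely elastic case $\gamma=0$. We consider two lateral conditions:
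\begin{itemize}
\item[(P)] all functions are $L$-periodic in $x$;
\item[(C)] $0<x<L$, and $u=0$, $h=1$, $h_x=0$ for $x=0$ and $x=L$.
\end{itemize}

Weak solutions of such systems were constructed up to the first contact by Chambolle, Desjardins, Esteban and Grandmont \cite{cdeg} with damping, and by Grandmont \cite{g} and Muha and \v{C}ani\'c \cite{mc} without it. For local strong solutions see \cite{bdv,leq} when $\gamma>0$ and \cite{bt} when $\gamma=0$.

For rigid bodies, Hesla \cite{hesla} and Hillairet \cite{h} proved that a disc does not reach a wall in finite time; see \cite{bhps} for an ellipse. G\'erard-Varet and Hillairet \cite{gvh} showed that a body of class $C^{1,s}$ can collide if $s<1/2$. The energy of a beam controls $h$ only in $H^2\subset C^{1,1/2}$, which is exactly the borderline, and the shape of the gap is now one of the unknowns.

The closest result to ours is due to Grandmont and Hillairet \cite{gh}. For (P) with $\gamma>0$ they proved that strong solutions have no contact and are global. They multiply the beam equation by $h_{xx}$ and obtain a bound for $\int dx/h$, the entropy of thin-film theory \cite{bf}. The inertia of the beam then produces the term $\rho_s\int h_{tx}^2\,dx$ with the wrong sign, and it is the damping that controls this term. The viscosity of the fluid gives only half a space derivative of $h_t$, so the argument breaks down at $\gamma=0$.

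Later work on $\gamma=0$ has left contact undecided. Casanova, Grandmont and Hillairet \cite{cgh} built a theory of global weak solutions which allows for it. Schwarzacher and Su \cite{ss} proved that strong solutions with large data exist until it happens. The no-contact theorems of Breit and Roy \cite{br}, for compressible fluids, and of Bukal, Kukavica, Li and Muha \cite{bklm}, in three dimensions, assume more regularity than the energy provides. With Navier slip instead of the no-slip condition, contact can occur, as Tawri and Ward \cite{tw} have shown. To our knowledge the question for \eqref{system} with $\gamma=0$ has remained open. We answer it here.

Our approach resembles H.G. Li's analysis of the field between two nearly touching conductors \cite{li}. There the field is split into a regular part and an explicit singular part, which is a function of the normalized height in the gap. The singular energy equals the integral of the reciprocal gap width up to a bounded term. The errors are controlled by local energy estimates, going back to \cite{bll}, on cells where the width is almost constant. Similar features appear here both for the fluid and for the beam. The new step is a decomposition
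\begin{equation}\label{decomp}
h=g+r,
\end{equation}
in which $g$ is smooth on cells of length comparable to $h^{3/4}$. We use $g_{xx}$ as the multiplier. At this scale, and only at this scale, the fluid dissipation controls the inertia term while the bending term controls the remainder $r$.

\subsection{Notations and Main Results}
Let $\T=\R/L\mathbb{Z}$. In case (C) we extend $u$ and $h$ periodically, which preserves the properties $u\in H^1$ and $h\in H^2$. Thus $x\in\T$ in both cases. An integral with no domain indicated is taken over $\T$. The norms of $L^2(\T)$, $L^\infty(\T)$ and $L^2(\Omega(t))$ are written $\|\cdot\|$, $\|\cdot\|_\infty$ and $\|\cdot\|_\Omega$. We set $\nabla^\perp=(-\partial_y,\partial_x)$ and
$$\Lambda(t)^2:=\|\nabla u\|_\Omega^2+\gamma\|h_{tx}\|^2+\|f\|_\Omega^2+\|F\|^2 .$$
The second term is absent if $\gamma=0$. For $0<T\leq\infty$ we work in the energy class: for some $M$,
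\begin{equation}\label{class}
\operatorname*{ess\,sup}_{0<t<T}\Big(\|u\|_\Omega^2+\|h_t\|^2+\|h\|_{H^2(\T)}^2\Big)+\int_0^T\Lambda^2\,dt\leq M^2 .
\end{equation}
Then $h\in C([0,T);C^1(\T))$. We always assume that $h_0:=h(0,\cdot)$ is positive on $\T$. Let $T_*$ be the first time at which $h$ has a zero, with $T_*=T$ if there is none.

\begin{definition}\label{def_weak}
A pair $(u,h)$ satisfying \eqref{class} is a \emph{weak solution} on $[0,T)$ if, for a.e.\ $t<T_*$, $\operatorname{div}u=0$ and the boundary conditions on $u$ hold in the sense of traces, and if
\begin{multline}\label{weak}
\int_0^{T_*}\Big\{\int_{\Omega(t)}\big(\rho_fu\cdot w_t+\rho_f\,u\otimes u:\nabla w-2\mu\,\D u:\D w+f\cdot w\big)\\
+\int\big(\rho_sh_tZ_{tx}-\alpha h_{xx}Z_{xxx}-\beta h_xZ_{xx}-\gamma h_{tx}Z_{xx}+FZ_x\big)\Big\}\,dt=0
\end{multline}
whenever $w=\nabla^\perp\psi$, the functions $\psi(t,x,y)$ and $Z(t,x)$ are smooth and compactly supported in $0<t<T_*$, $\psi=0$ near $\{y=0\}$, and $\psi=Z$ near the graph of $h$. In case (C) we also require $\psi$ and $Z$ to vanish near $\{x=0\}$, and $h(t,0)=1$.
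\end{definition}

Note that $w=Z_xe_2$ on the beam. The class of test functions is deliberately small, and nothing is required of the equations after $T_*$, so the usual notions of weak and strong solution are covered. Incompressibility implies that the mean height $\bar h=L^{-1}\int h$ is constant on $[0,T_*)$.

Unless we say otherwise, $C$ is a positive constant depending only on $L$, $\rho_f$, $\rho_s$, $\mu$, $\alpha$, $\beta$, $\bar h$, $M$ and an upper bound for $\gamma$. In particular it does not depend on $T$ or on $\min h_0$, and it stays bounded as $\gamma\to0$. We write $O(1)$ for a quantity bounded by such a constant.

\begin{theorem}\label{thm1}
Let $\gamma\geq0$ and let $(u,h)$ be a weak solution on $[0,T)$. Then $T_*=T$. More precisely, for all $0\leq t<T$:

(i) in case {\rm(P)},
\begin{equation}\label{mainP}
\int\frac{dx}{h(t,x)}\leq\int\frac{dx}{h_0}+C,\qquad
\min_{\T}h(t,\cdot)\geq\frac1C\Big(1+\int\frac{dx}{h_0}\Big)^{-3};
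\end{equation}

(ii) in case {\rm(C)},
\begin{equation}\label{mainC}
\int\frac{dx}{h(t,x)}\leq\int\frac{dx}{h_0}+C(1+t),\qquad
\min_{\T}h(t,\cdot)\geq\frac1C\Big(1+t+\int\frac{dx}{h_0}\Big)^{-3}.
\end{equation}
\end{theorem}

\begin{remark}
There is no smallness, symmetry or additional regularity assumption. The theorem goes beyond \cite{gh} even for $\gamma>0$: it applies to all weak solutions and to clamped beams, and \eqref{mainP} is uniform in time and as $\gamma\to0$. Forces that are only locally square integrable in time, such as gravity, are covered by taking $T$ finite. We make no claim for strings ($\alpha=0$) or in three dimensions.
\end{remark}

The energy of a solution is
$$E(t):=\tfrac12\big(\rho_f\|u\|_\Omega^2+\rho_s\|h_t\|^2+\alpha\|h_{xx}\|^2+\beta\|h_x\|^2\big).$$
We recall two existence results. They are used only in Corollary \ref{cor}.

\begin{thmA}
Consider {\rm(P)} with $\gamma=0$, $f=0$, $F=0$ and $\min h_0>0$.

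(a) {\rm(\cite{cgh})} Let $h_0\in H^2(\T)$, let $h_1\in L^2(\T)$ have mean zero, and let $u_0\in L^2(\Omega(0))$ be divergence free, with normal trace zero on the bottom and equal to that of $h_1e_2$ on the beam. For every $T<\infty$ there is a weak solution on $[0,T)$ with these data, and $E(t)+\mu\int_0^t\|\nabla u\|_\Omega^2\leq E(0)$ for a.e.\ $t$.

(b) {\rm(\cite{ss})} For sufficiently regular and compatible data of any size there is a unique strong solution on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, then $\liminf_{t\to T_{\max}}\min_\T h(t,\cdot)=0$.
\end{thmA}

\begin{corollary}\label{cor}
The solutions in Theorem A satisfy $h\geq c>0$, where $c$ depends only on the data and the coefficients. In particular $T_{\max}=\infty$: the undamped system has global strong solutions for data of any size.
\end{corollary}

The uniform bound also determines the behavior for large time.

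\begin{theorem}\label{thm2}
Consider {\rm(P)} with $\gamma\geq0$, $f=0$ and $F=0$. Let $(u,h)$ be a weak solution on $[0,\infty)$ such that
\begin{equation}\label{energy}
E(t)+\int_s^t\big(\mu\|\nabla u\|_\Omega^2+\gamma\|h_{tx}\|^2\big)\leq E(s)\quad\mbox{for a.e.}~0<s<t,
\end{equation}
as is the case for strong solutions. Then
$$\|u\|_\Omega^2+\|h_t\|^2+\|h-\bar h\|_{H^2(\T)}^2\leq C_1e^{-t/C_1}\quad\mbox{for a.e.}~t>0,$$
where $C_1$ depends only on $\int dx/h_0$ and on the same quantities as $C$.
\end{theorem}

\subsection{The outline of the proof of Theorems \ref{thm1} and \ref{thm2}}
We state the ingredients here and deduce the theorems from them. From now on $0<t<T_*$. The first ingredient collects classical facts about positive functions.

\begin{lemma}\label{lem_pos}
Let $k\in H^2(\T)$ be positive. With $C$ depending only on $L$ and a bound for $\|k\|_{H^2}$,
\begin{equation}\label{pos}
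|k_x|\leq Ck^{1/3},\qquad\int\Big(\frac{k_x^2}{k}+\frac{k_x^4}{k^2}\Big)\leq C,\qquad(\min k)^{-1/3}\leq C\int\frac{dx}{k}.
\end{equation}
If $k\in C^2(\T)$, then also $k_x^2\leq2\|k_{xx}\|_\infty\,k$.
\end{lemma}

So it is enough to bound $\int dx/h$. Introduce the stream function and its value on the beam,
$$\varphi(t,x,y):=-\int_0^yu_1(t,x,y')\,dy',\qquad Q(t,x):=\varphi(t,x,h(t,x)).$$
The divergence and boundary conditions give
\begin{equation}\label{flux}
u=\nabla^\perp\varphi,\qquad h_t=Q_x .
\end{equation}
Since $u=0$ on the bottom, $|u(t,x,y)|^2\leq h\int_0^h|u_y|^2\,dy'$. Hence
\begin{equation}\label{diss}
\|h^{-3/2}Q\|\leq\Lambda,\qquad\|h^{-1/2}h_t\|\leq\Lambda,\qquad\|h^{-1}u\|_\Omega\leq\Lambda .
\end{equation}

Our test fields are functions of the normalized height $z=y/h$. Let
$$\cZ:=L^\infty_{\rm loc}(0,T_*;H^3(\T))\cap W^{1,\infty}_{\rm loc}(0,T_*;H^1(\T)),$$
and for $Z\in\cZ$ put
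\begin{equation}\label{psi}
\psi:=Z(t,x)\,\chi\Big(\frac{y}{h(t,x)}\Big),\qquad\chi(z):=3z^2-2z^3 .
\end{equation}
The cubic profile is that of lubrication theory, as in \cite{h,gh}. Testing with $\nabla^\perp\psi$ produces the principal part
\begin{equation}\label{P}
\cP[Z]:=-12\mu\int\frac{QZ}{h^3}-\alpha\int h_{xx}Z_{xxx}-\beta\int h_xZ_{xx}+\rho_s\int h_tZ_{tx}
\end{equation}
and a remainder, which we measure by
$$A[Z]:=\|Z_x\|_{H^1}+\|h^{-1/2}Z\|_\infty,\qquad B[Z]:=\|Z\|_\infty+\|hZ_x\|_\infty+\|h^2Z_{xx}\|_\infty .$$

\begin{prop}\label{prop_mom}
There are functions $\cK[Z]$ and $\cR[Z]$ of $t$, linear in $Z\in\cZ$, such that for a.e.\ $t$
\begin{align}
|\cK[Z]|&\leq C\big(\|u\|_\Omega+\|h_t\|\big)\big(\|Z_x\|+\|h^{-1/2}Z\|\big),\label{K_est}\\
|\cR[Z]|&\leq C\Lambda\big(A[Z]+\|Z_t\|\big)+C\Lambda^2B[Z].\label{R_est}
\end{align}
The identity
\begin{equation}\label{mom}
\frac{d}{dt}\cK[Z]=\cP[Z]+\cR[Z]\quad\mbox{in}~\mathcal{D}'(0,T_*)
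\end{equation}
holds for every $Z\in\cZ$ in case {\rm(P)}, and for every $Z\in\cZ$ vanishing in a fixed neighborhood of $x=0$ in case {\rm(C)}.
\end{prop}

The choice in \cite{gh} is $Z=h_x$, which is not available to us. Instead we set
\begin{equation}\label{ell}
\ell:=\varepsilon h^{3/4},
\end{equation}
where $\varepsilon>0$ is a small constant, depending only on $L$ and $M$, fixed in Section \ref{sec_g}. For each $t$ let $g(t,\cdot)$ be the unique minimizer in $H^3(\T)$ of
$$\int\big(g_{xxx}^2+\ell^{-6}(g-h)^2\big).$$
This is a smoothing spline with a variable penalty; such splines are known to act like mollifiers of variable width \cite{sil}. With $r=h-g$ as in \eqref{decomp}, we have $g\in H^6(\T)$ and
\begin{equation}\label{EL}
r=-\ell^6\partial_x^6g .
\end{equation}
We denote the minimum value by
$$N(t)^2:=\|g_{xxx}\|^2+\|\ell^{-3}r\|^2 .$$

\begin{prop}\label{prop_g}
For each $t$,
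\begin{gather}
-\int h_{xx}\,\partial_x^4g=N^2,\qquad\int h_{xx}g_{xx}\geq0,\label{g_sign}\\
\sum_{j=2}^5\|\ell^{j-2}\partial_x^jg\|+\|\ell^{-2}r\|+\|\ell^{1/2}g_{xx}\|_\infty+\|\ell^{3/2}g_{xxx}\|_\infty\leq C,\label{g_bound}\\
\tfrac12h\leq g\leq\tfrac32h,\qquad|g_x|\leq Ch^{1/3},\label{g_point}\\
\|h^{-1/2}g_x\|\leq C,\qquad\|h^{-1/2}g_x\|_\infty\leq CN .\label{g_root}
\end{gather}
\end{prop}

The next estimate takes the place of the damping.

\begin{prop}\label{prop_gt}
We have $g\in W^{1,\infty}_{\rm loc}(0,T_*;H^6(\T))$, and for a.e.\ $t$
\begin{equation}\label{gt}
\sum_{j=0}^3\|\ell^{j-1}\partial_x^jg_t\|\leq C\|\ell^{-2}Q\|\leq C\Lambda .
\end{equation}
\end{prop}

Finally, the singular viscous term in $\cP[g_x]$ is a time derivative, up to an error that can be absorbed.

\begin{prop}\label{prop_S}
The function
$$\cS(t):=\int\Big(\frac2g-\frac{h}{g^2}\Big)$$
is locally Lipschitz on $(0,T_*)$, and
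\begin{equation}\label{S}
\cS=\int\frac{dx}{h}+O(1),\qquad\Big|12\int\frac{Qg_x}{h^3}+6\,\frac{d\cS}{dt}\Big|\leq C\Lambda N\quad\mbox{a.e.}
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf STEP 1.} We estimate the right side of \eqref{mom} for $Z=g_x$, which belongs to $\cZ$ by Proposition \ref{prop_gt}. By \eqref{flux} and \eqref{gt}, the inertia term satisfies
\begin{equation}\label{inertia}
\Big|\int h_tg_{txx}\Big|=\Big|\int Qg_{txxx}\Big|\leq\|\ell^{-2}Q\|\,\|\ell^2g_{txxx}\|\leq C\Lambda^2 .
\end{equation}
By \eqref{g_sign}, the two elastic terms in $\cP[g_x]$ add up to at least $\alpha N^2$. With \eqref{S} we get
$$\cP[g_x]\geq6\mu\frac{d\cS}{dt}+\alpha N^2-C\Lambda N-C\Lambda^2 .$$
Since $g_{xx}$ has mean zero, \eqref{g_root} gives $A[g_x]\leq CN$. By \eqref{g_bound} and \eqref{g_point},
$$|g_x|\leq C,\qquad h|g_{xx}|\leq Ch^{5/8},\qquad h^2|g_{xxx}|\leq Ch^{7/8},$$
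so $B[g_x]\leq C$. Also $\|g_{tx}\|\leq C\Lambda$ by \eqref{gt}. Thus $|\cR[g_x]|\leq C\Lambda N+C\Lambda^2$, and Young's inequality yields
\begin{equation}\label{key}
\cP[g_x]+\cR[g_x]\geq6\mu\frac{d\cS}{dt}+\frac\alpha2N^2-C\Lambda^2 .
\end{equation}

\noindent{\bf STEP 2.} In case (P), \eqref{mom} and \eqref{key} give
$$\frac{d}{dt}\big(6\mu\cS-\cK[g_x]\big)\leq C\Lambda^2\quad\mbox{in}~\mathcal{D}'(0,T_*).$$
By \eqref{K_est}, \eqref{g_bound} and \eqref{g_root}, $|\cK[g_x]|\leq C$. Integrating and using \eqref{class} and \eqref{S}, we obtain
$$\int\frac{dx}{h(t,x)}\leq\int\frac{dx}{h(s,x)}+C\quad\mbox{for a.e.}~0<s<t<T_*.$$
As $h$ is continuous and positive on $[0,T_*)\times\T$, this holds for $s=0$ and every $t<T_*$. The last inequality in \eqref{pos} now gives the lower bound in \eqref{mainP} for $t<T_*$. If $T_*<T$, that bound would persist at $t=T_*$ by continuity, contradicting the definition of $T_*$.

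\noindent{\bf STEP 3.} In case (C) we have $h(t,0)=1$ and $|h_x|\leq C$, so $h\geq1/2$ on a fixed interval $I$ around $x=0$ of length $1/C$. Choose a smooth function $\eta(x)$ that vanishes near $x=0$ and equals $1$ outside $I$, and put $Z^1=(1-\eta)g_x$. On $I$ the length $\ell$ is bounded below. Therefore \eqref{g_bound}, \eqref{g_point} and \eqref{gt} give
$$\|Z^1\|_{H^3}+A[Z^1]+B[Z^1]\leq C,\qquad\|Z^1_t\|_{H^1}\leq C\Lambda .$$
Using \eqref{diss}, we deduce $|\cP[Z^1]|+|\cR[Z^1]|\leq C(1+\Lambda^2)$. Apply \eqref{mom} to $\eta g_x=g_x-Z^1$. By linearity and \eqref{key},
$$\frac{d}{dt}\big(6\mu\cS-\cK[\eta g_x]\big)\leq C(1+\Lambda^2).$$
Again $|\cK[\eta g_x]|\leq C$, and we conclude as in Step 2.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The solutions in (a) satisfy the energy inequality, and those in (b) satisfy the energy identity. Together with the conservation of $\bar h$, this gives \eqref{class} with $M$ depending only on the data and the coefficients. Now apply \eqref{mainP}.
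\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
In this proof $C$ may also depend on $\int dx/h_0$, so that $1/C\leq h\leq C$ by Theorem \ref{thm1}. Let $Z\in\cZ$ be the primitive of $h-\bar h$ with mean zero. By \eqref{flux}, $Z_t$ equals $Q$ minus its mean. Hence
$$\|Z_t\|\leq C\Lambda,\qquad A[Z]\leq C\|h_{xx}\|,\qquad B[Z]\leq C,\qquad|\cK[Z]|\leq CE .$$
Since $Z_{xxx}=h_{xx}$, $Z_{xx}=h_x$ and $Z_{tx}=h_t$, Proposition \ref{prop_mom} and \eqref{diss} give
$$\frac{d}{dt}\cK[Z]+\frac\alpha2\|h_{xx}\|^2\leq C\Lambda^2 .$$
By \eqref{diss} we also have $E\leq C(\Lambda^2+\|h_{xx}\|^2)$. Combining these with \eqref{energy}, we find for a.e.\ $s<t$
$$\int_s^tE\leq C\big(E(s)+E(t)\big)+C\int_s^t\Lambda^2\leq CE(s).$$
The rest is a standard argument \cite{kom}. The function $Y(s)=\int_s^\infty E$ is bounded by $C$ and satisfies $Y\leq-CY'$ a.e., so $Y(s)\leq Ce^{-s/C}$. By \eqref{energy}, $E(t)\leq Y(t-1)$ for a.e.\ $t>1$. Since $E\leq C$ and $\|h-\bar h\|_{H^2}\leq C\|h_{xx}\|$, the theorem follows.
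\end{proof}

\begin{remark}
The exponent in \eqref{ell} is dictated by two opposite requirements. The inertia estimate \eqref{inertia} needs $\ell^4\gtrsim h^3$, and the estimate \eqref{err1} below needs $\ell^4\lesssim h^3$. The scale can be used because it is shorter than $h^{2/3}$, the length over which the bending energy keeps $h$ comparable to a constant.
\end{remark}

Section \ref{sec_g} contains the proofs of Lemma \ref{lem_pos} and Propositions \ref{prop_g} and \ref{prop_gt}. Proposition \ref{prop_S} is proved in Section \ref{sec_S}, and Proposition \ref{prop_mom} in Section \ref{sec_mom}.

\section{The estimates of $g$}\label{sec_g}

In this section primes denote derivatives in $x$, and constants are independent of $\varepsilon$ unless we indicate otherwise.

\begin{proof}[Proof of Lemma \ref{lem_pos}]
Regard $k$ as a periodic function on $\R$. Its derivative is H\"older continuous with exponent $1/2$ and constant $\|k''\|$, so
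\begin{equation}\label{taylor}
0<k(x+s)\leq k(x)+k'(x)s+C|s|^{3/2},\qquad x,s\in\R .
\end{equation}
The choice $s=\pm k(x)^{2/3}$ gives the first inequality in \eqref{pos}. Integration by parts gives
$$\int\frac{(k')^4}{k^2}=3\int\frac{(k')^2k''}{k}\leq3\|k''\|\Big(\int\frac{(k')^4}{k^2}\Big)^{1/2},$$
and the second inequality follows. Let $m=\min k\leq C$. Applying \eqref{taylor} at a minimum point, we see that $k\leq2m$ on an interval of length $m^{2/3}/C<L$. This proves the third. For the last assertion, the polynomial $s\mapsto k(x)+k'(x)s+\frac12\|k''\|_\infty s^2$ is nonnegative, so its discriminant is nonpositive.
\end{proof}

By the first inequality in \eqref{pos},
\begin{equation}\label{slow}
|\ell'|=\tfrac34\varepsilon h^{-1/4}|h'|\leq C\varepsilon,\qquad\ell\leq C\varepsilon .
\end{equation}
We take $\varepsilon$ so small that $|\ell'|\leq1/4$ and $\ell\leq L/8$. It will be decreased finitely many times below. Thus $\ell$ is almost constant on intervals of length $\ell$, and we can interpolate one such cell at a time.

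\begin{lemma}\label{lem_int}
Let $n\geq1$, $s\in\R$ and $v\in H^n(\T)$. With $C$ depending only on $n$ and $s$,
$$\sum_{j=0}^n\|\ell^{s+j}v^{(j)}\|+\sum_{j=0}^{n-1}\|\ell^{s+j+1/2}v^{(j)}\|_\infty\leq C\big(\|\ell^sv\|+\|\ell^{s+n}v^{(n)}\|\big).$$
\end{lemma}

\begin{proof}
On the cell $I_\xi=(\xi-\ell(\xi),\xi+\ell(\xi))$ we have $\frac34\ell(\xi)\leq\ell\leq\frac54\ell(\xi)$. Rescaling $I_\xi$ to $(-1,1)$ and using the standard interpolation and Sobolev inequalities, we obtain the assertion with all norms taken over $I_\xi$. This gives the pointwise bounds. For the integral bounds, cover $\T$ by finitely many cells so that each point lies in at most two, and add the squares of the local inequalities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_g}]
{\bf STEP 1.} By \eqref{EL},
$$-\int h''g^{(4)}=-\int(g+r)g^{(6)}=\|g'''\|^2+\|\ell^{-3}r\|^2=N^2 .$$
Next,
$$\int r''g''=\int rg^{(4)}=-\int\ell^6g^{(6)}g^{(4)}=\|\ell^3g^{(5)}\|^2+6\int\ell^5\ell'g^{(5)}g^{(4)} .$$
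By \eqref{slow} and Lemma \ref{lem_int} with $v=g''$, $n=3$, $s=0$, the last term is bounded by
$$C\varepsilon\|\ell^3g^{(5)}\|\,\|\ell^2g^{(4)}\|\leq C\varepsilon\big(\|g''\|^2+\|\ell^3g^{(5)}\|^2\big).$$
For small $\varepsilon$ we conclude that
\begin{equation}\label{coercive}
\int h''g''\geq\tfrac12\big(\|g''\|^2+\|\ell^3g^{(5)}\|^2\big).
\end{equation}
This proves \eqref{g_sign}. It also gives $\|g''\|+\|\ell^3g^{(5)}\|\leq C\|h''\|\leq C$, and Lemma \ref{lem_int} yields all the bounds on $g$ in \eqref{g_bound}.

\noindent{\bf STEP 2.} We turn to $r$. By Step 1, $\|r''\|\leq C$. Lemma \ref{lem_int} with $v=r$, $n=2$, $s=-2$ gives
\begin{equation}\label{r_int}
\|\ell^{-1}r'\|+\|\ell^{-3/2}r\|_\infty+\|\ell^{-1/2}r'\|_\infty\leq C\big(\|\ell^{-2}r\|+1\big).
\end{equation}
On the other hand, by \eqref{EL},
\begin{align*}
\|\ell^{-2}r\|^2&=-\int\ell^2rg^{(6)}=\int(\ell^2r)'g^{(5)}\\
&\leq C\big(\|\ell^{-1}r'\|+\|\ell^{-2}r\|\big)\|\ell^3g^{(5)}\|\leq C\big(\|\ell^{-2}r\|+1\big).
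\end{align*}
Hence $\|\ell^{-2}r\|\leq C$, which completes \eqref{g_bound}, and \eqref{r_int} becomes
\begin{equation}\label{r_point}
|r|\leq C\ell^{3/2},\qquad|r'|\leq C\ell^{1/2}.
\end{equation}
Since $\ell^{3/2}=\varepsilon^{3/2}h^{9/8}\leq C\varepsilon^{3/2}h$, we have $|r|\leq h/2$ for small $\varepsilon$. Moreover $|g'|\leq|h'|+Ch^{3/8}\leq Ch^{1/3}$. This is \eqref{g_point}.

\noindent{\bf STEP 3.} The function $g$ is positive, comparable to $h$, and bounded in $H^2$. So the first bound in \eqref{g_root} follows from Lemma \ref{lem_pos} applied to $g$. For the second, periodicity gives
$$\max g-\min g+\|g'\|_\infty+\|g''\|_\infty\leq C\|g'''\|\leq CN,$$
while $\max g\geq\bar h/2$. Hence there is $c_0>0$, depending only on $L$ and $\bar h$, such that $N\leq c_0$ implies $g\geq\bar h/4$. In that case $(g')^2/g\leq CN^2$. If $N>c_0$, the last assertion of Lemma \ref{lem_pos} gives $(g')^2/g\leq2\|g''\|_\infty\leq CN\leq CN^2/c_0$.
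\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_gt}]
{\bf STEP 1.} We derive the equation for $g_t$. Write \eqref{EL} as
\begin{equation}\label{EL2}
-g^{(6)}+\ell^{-6}g=\ell^{-6}h .
\end{equation}
On a compact subinterval of $(0,T_*)$, $h$ is bounded above and below by positive constants, and the operator on the left has a uniformly bounded inverse from $L^2$ to $H^6$. If the subscripts $1,2$ refer to two times in this interval, then
$$-(g_1-g_2)^{(6)}+\ell_1^{-6}(g_1-g_2)=\ell_1^{-6}h_1-\ell_2^{-6}h_2-(\ell_1^{-6}-\ell_2^{-6})g_2 .$$
The $L^2$ norm of the right side is at most a constant times $\|h_1-h_2\|\leq M|t_1-t_2|$. So $g$ is locally Lipschitz in time with values in $H^6$, and \eqref{EL2} can be differentiated. Since $(\ell^{-6})_t=-\frac92\ell^{-6}h_t/h$ and $h_t=Q'$, the function $v=g_t$ solves, for a.e.\ $t$,
\begin{equation}\label{eq_v}
-v^{(6)}+\ell^{-6}v=\ell^{-6}a\,Q',\qquad a:=1-\frac{9r}{2h}.
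\end{equation}
From \eqref{r_point}, $\ell^{3/2}\leq Ch$ and $h'/h=\frac43\ell'/\ell$ we get
\begin{equation}\label{a}
|a|\leq C,\qquad|a'|\leq C\Big(\frac{\ell^{1/2}}{h}+\frac{|\ell'|}{\ell}\Big)\leq\frac C\ell .
\end{equation}

\noindent{\bf STEP 2.} We need a weighted energy estimate for \eqref{eq_v}; it is a continuous version of the iteration over cells in \cite{bll,li}. The natural weight $\ell^4$ is not smooth enough, so we average it. Take $0\leq\omega\in C_c^\infty(-1,1)$ with integral $1$, and define the smooth periodic function
$$W(x):=\int_\R\omega\Big(\frac{x-\xi}{\ell(\xi)}\Big)\ell(\xi)^3\,d\xi .$$
Only points with $|x-\xi|\leq2\ell(x)$ contribute. For these points, \eqref{slow} gives $\ell(\xi)=\ell(x)(1+O(\varepsilon))$, and so, for $0\leq j\leq3$,
$$\omega^{(j)}\Big(\frac{x-\xi}{\ell(\xi)}\Big)\ell(\xi)^{3-j}=\ell(x)^{3-j}\Big[\omega^{(j)}\Big(\frac{x-\xi}{\ell(x)}\Big)+O(\varepsilon)\Big].$$
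We integrate in $\xi$ and use that $\omega^{(j)}$ has integral zero for $j\geq1$. For small $\varepsilon$ this gives
\begin{equation}\label{W}
\tfrac12\ell^4\leq W\leq2\ell^4,\qquad|W^{(j)}|\leq C\varepsilon\ell^{4-j},\quad j=1,2,3 .
\end{equation}

\noindent{\bf STEP 3.} Multiplying \eqref{eq_v} by $Wv$ and integrating by parts,
\begin{equation}\label{weighted}
\int v'''(Wv)'''+\int\ell^{-6}Wv^2=-\int Q\,(\ell^{-6}aWv)' .
\end{equation}
Let $X=\sum_{j=0}^3\|\ell^{j-1}v^{(j)}\|$. By Lemma \ref{lem_int} with $n=3$, $s=-1$,
$$X^2\leq C\big(\|\ell^2v'''\|^2+\|\ell^{-1}v\|^2\big)\leq C\int\big(W(v''')^2+\ell^{-6}Wv^2\big).$$
The other terms on the left of \eqref{weighted} contain a derivative of $W$. By \eqref{W} their sum is at most
$$C\varepsilon\sum_{j=1}^3\int\ell^2|v'''|\cdot\ell^{2-j}|v^{(3-j)}|\leq C\varepsilon X^2 .$$
By \eqref{slow}, \eqref{a} and \eqref{W}, the right side of \eqref{weighted} is at most
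$$C\int|Q|\big(\ell^{-3}|v|+\ell^{-2}|v'|\big)\leq C\|\ell^{-2}Q\|\,X .$$
For small $\varepsilon$ we obtain $X\leq C\|\ell^{-2}Q\|$.

All the smallness conditions on $\varepsilon$ have involved only $L$ and $M$. We now fix $\varepsilon$ and let constants depend on it. By \eqref{diss}, $\|\ell^{-2}Q\|=\varepsilon^{-2}\|h^{-3/2}Q\|\leq C\Lambda$, and \eqref{gt} is proved.
\end{proof}

\section{Proof of Proposition \ref{prop_S}}\label{sec_S}

\noindent{\bf STEP 1.} We have the algebraic identity
$$\frac1h-\Big(\frac2g-\frac h{g^2}\Big)=\frac{r^2}{hg^2}.$$
Since $\ell^4=\varepsilon^4h^3$, \eqref{g_point} and \eqref{g_bound} give
$$0\leq\int\frac{dx}h-\cS\leq4\int\frac{r^2}{h^3}=4\varepsilon^4\|\ell^{-2}r\|^2\leq C .$$
This is the first part of \eqref{S}.

\noindent{\bf STEP 2.} Locally in time, $h$ and $g$ are bounded above and below by positive constants and are Lipschitz with values in $L^2$. So $\cS$ is locally Lipschitz, and
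$$\frac{d\cS}{dt}=-\int\frac{h_t}{g^2}+2\int\frac{rg_t}{g^3}.$$
By \eqref{flux}, $\int h_tg^{-2}=\int Q_xg^{-2}=2\int Qg_xg^{-3}$. Therefore
\begin{equation}\label{S_id}
12\int\frac{Qg_x}{h^3}+6\frac{d\cS}{dt}=12\int\frac{rg_t}{g^3}+12\int Qg_x\Big(\frac1{h^3}-\frac1{g^3}\Big).
\end{equation}

\noindent{\bf STEP 3.} For the first term on the right, \eqref{g_point} and \eqref{gt} give
\begin{equation}\label{err1}
\Big|\int\frac{rg_t}{g^3}\Big|\leq8\Big\|\frac{\ell^4}{h^3}\Big\|_\infty\|\ell^{-3}r\|\,\|\ell^{-1}g_t\|\leq CN\Lambda .
\end{equation}
For the second we use $|h^{-3}-g^{-3}|\leq C|r|h^{-4}$. By \eqref{diss} and \eqref{g_point},
$$\int\frac{|Q|\,|g_x|\,|r|}{h^4}\leq\|h^{-3/2}Q\|\,\|h^{-1/4}g_x\|_\infty\,\|h^{-9/4}r\|\leq C\Lambda N,$$
because $|g_x|\leq Ch^{1/3}\leq Ch^{1/4}$ and $\|h^{-9/4}r\|=\varepsilon^3\|\ell^{-3}r\|$. Inserting the two bounds in \eqref{S_id} completes the proof.\qed

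\section{The proof of Proposition \ref{prop_mom}}\label{sec_mom}

For $Z\in\cZ$ let $\psi$ be given by \eqref{psi} and let $w=\nabla^\perp\psi$. We define
\begin{align}
\cK[Z]:={}&\rho_f\int_{\Omega(t)}u\cdot w+\rho_s\int h_tZ_x,\label{K}\\
\cR[Z]:={}&-\mu\int_{\Omega(t)}(2\varphi_{yy}+\varphi_{xx})\psi_{xx}-\rho_f\int_{\Omega(t)}\Delta\varphi\,\psi_t-\rho_f\int h_th_xZ_t\nonumber\\
&+\int_{\Omega(t)}\big(\rho_f\,u\otimes u:\nabla w+f\cdot w\big)+\int\big(FZ_x-\gamma h_{tx}Z_{xx}\big).\label{R}
\end{align}
With $\chi$ and its derivatives $\chi',\chi''$ evaluated at $z=y/h$, we have
\begin{equation}\label{derivs}
\begin{aligned}
\psi_y&=\frac Zh\chi',\qquad\psi_x=Z_x\chi-\frac{Zh_x}hz\chi',\qquad\psi_t=Z_t\chi-\frac{Zh_t}hz\chi',\\
\psi_{yy}&=\frac Z{h^2}\chi'',\qquad\psi_{xy}=\frac{Z_x}h\chi'-\frac{Zh_x}{h^2}(\chi'+z\chi''),\\
\psi_{xx}&=Z_{xx}\chi-\frac{2Z_xh_x+Zh_{xx}}hz\chi'+\frac{Zh_x^2}{h^2}(2z\chi'+z^2\chi'').
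\end{aligned}
\end{equation}

\subsection{Proof of the identity \eqref{mom}}
{\bf STEP 1.} We first remove one derivative from the term $u\cdot w_t$. Let $\Theta(x,y)$ be smooth. Since $u=0$ on the bottom, $u=h_te_2$ on the beam and $\operatorname{curl}u=\Delta\varphi$, integration by parts gives, for a.e.\ $t$,
\begin{equation}\label{curl}
\int_{\Omega(t)}u\cdot\nabla^\perp\Theta=-\int_{\Omega(t)}\Delta\varphi\;\Theta-\int h_th_x\,\Theta(x,h)\,dx .
\end{equation}

Fix $\theta\in C_c^\infty(0,T_*)$. Extend $\chi$ by $0$ for $z<0$ and by $1$ for $z>1$, so that $\chi\in W^{2,\infty}(\R)$. Choose smooth functions $\chi_n$, equal to $0$ for $z\leq1/n$ and to $1$ for $z\geq1-1/n$, which are bounded in $W^{2,\infty}$ and converge to $\chi$ a.e.\ together with two derivatives. Let $h^\delta$ and $Z^\delta$ be mollifications in $(t,x)$, and set
$$\psi^{n,\delta}:=Z^\delta\chi_n(y/h^\delta).$$
On the support of $\theta$, the function $h$ is bounded below and $h^\delta\to h$ uniformly. So for fixed $n$ and small $\delta$, the pair $(\theta\psi^{n,\delta},\theta Z^\delta)$ is admissible in \eqref{weak}. We rewrite the term containing $\theta\nabla^\perp\psi_t^{n,\delta}$ by \eqref{curl}, noting that $\psi_t^{n,\delta}=Z_t^\delta$ on the beam.

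After this, each term is a continuous linear functional of $\psi^{n,\delta}$, its first two space derivatives and its time derivative in $L^2$ of the space-time fluid domain, or of $Z^\delta$ in $L^2_tH^3_x\cap H^1_tH^1_x$. For the convective term we use $u\in L^4_tL^4_{x,y}$. This follows from Ladyzhenskaya's inequality, since the domains $\Omega(t)$ are uniformly Lipschitz on the support of $\theta$.

As $\delta\to0$, the functions $h^\delta$, $h^\delta_x$, $Z^\delta$, $Z^\delta_x$ converge uniformly on the support of $\theta$. The functions $h^\delta_{xx}$ and $h^\delta_t$ converge in $L^2_{t,x}$, and $Z^\delta\to Z$ in $L^2_tH^3_x\cap H^1_tH^1_x$. In view of \eqref{derivs} we may let $\delta\to0$, and then $n\to\infty$ by dominated convergence. The result is
\begin{align}
\frac d{dt}\cK[Z]={}&-2\mu\int_{\Omega(t)}\D u:\D w-\rho_f\int_{\Omega(t)}\Delta\varphi\,\psi_t-\rho_f\int h_th_xZ_t\nonumber\\
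&+\int_{\Omega(t)}\big(\rho_f\,u\otimes u:\nabla w+f\cdot w\big)\label{limit}\\
&+\int\big(\rho_sh_tZ_{tx}-\alpha h_{xx}Z_{xxx}-\beta h_xZ_{xx}-\gamma h_{tx}Z_{xx}+FZ_x\big)\nonumber
\end{align}
in $\mathcal{D}'(0,T_*)$.

\noindent{\bf STEP 2.} It remains to separate the singular part of the viscous term. If $v_1\in H^1_0(\Omega(t))$ and $v_2\in H^1(\Omega(t))$, the Jacobian determinant of $(v_1,v_2)$ has integral zero. Both $\varphi_y=-u_1$ and $\psi_y$ belong to $H^1_0(\Omega(t))$, the latter because $\chi'(0)=\chi'(1)=0$. Taking the pairs $(\varphi_y,\psi_x)$ and $(\psi_y,\varphi_x)$, we get
$$\int_{\Omega(t)}\varphi_{xy}\psi_{xy}=\int_{\Omega(t)}\varphi_{yy}\psi_{xx}=\int_{\Omega(t)}\varphi_{xx}\psi_{yy}.$$
Consequently
\begin{align*}
2\int_{\Omega(t)}\D u:\D w&=\int_{\Omega(t)}\big(4\varphi_{xy}\psi_{xy}+(\varphi_{xx}-\varphi_{yy})(\psi_{xx}-\psi_{yy})\big)\\
&=\int_{\Omega(t)}\varphi_{yy}\psi_{yy}+\int_{\Omega(t)}(2\varphi_{yy}+\varphi_{xx})\psi_{xx}.
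\end{align*}
Since $\psi_{yyy}=-12Z/h^3$ and $\varphi_y$ vanishes at $y=0$ and $y=h$,
$$\int_0^h\varphi_{yy}\psi_{yy}\,dy=\frac{12Z}{h^3}\int_0^h\varphi_y\,dy=\frac{12QZ}{h^3}\quad\mbox{for a.e.}~x .$$
Substituting in \eqref{limit} and comparing with \eqref{P} and \eqref{R}, we obtain \eqref{mom}.

\subsection{Estimates for $\cK$ and $\cR$}
Recall that $h$ and $h_x$ are bounded, and that $|\nabla^2\varphi|=|\nabla u|$. We abbreviate $A=A[Z]$ and $B=B[Z]$.

\noindent{\bf STEP 1.} By \eqref{derivs}, after integrating in $y$,
\begin{equation}\label{w}
\|w\|_\Omega^2\leq C\int\Big(\frac{Z^2}h+Z_x^2\Big).
\end{equation}
This proves \eqref{K_est}. It also shows that the terms of \eqref{R} containing $f$, $F$ and $\gamma$ are bounded by $C\Lambda A$.

Next, by \eqref{derivs} and Lemma \ref{lem_pos},
$$\|\psi_{xx}\|_\Omega^2\leq C\|Z_{xx}\|^2+C\|Z_x\|_\infty^2\int\frac{h_x^2}h+C\Big\|\frac{Z^2}h\Big\|_\infty\int\Big(h_{xx}^2+\frac{h_x^4}{h^2}\Big)\leq CA^2 .$$
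So the first term of \eqref{R} is at most $C\Lambda A$. By \eqref{derivs} and \eqref{diss},
$$\|\psi_t\|_\Omega\leq C\|Z_t\|+C\|Z\|_\infty\|h^{-1/2}h_t\|\leq C\|Z_t\|+C\Lambda B,\qquad\|h_t\|\leq C\Lambda .$$
So the second and third terms are at most $C\Lambda\|Z_t\|+C\Lambda^2B$.

\noindent{\bf STEP 2.} Only the convective term is left. By \eqref{derivs},
$$|\nabla w|\leq CB\Big(\frac1{h^2}+\frac{|h_{xx}|}h\Big).$$
The first part contributes at most $CB\|h^{-1}u\|_\Omega^2\leq CB\Lambda^2$. For the second, put $U(x,z)=u(x,zh(x))$ for $0<z<1$. Then $|U_x|\leq C|\nabla u|$ at corresponding points, and $dy=h\,dz$. The Sobolev inequality in $x$ and \eqref{diss} give
\begin{align*}
\sup_x\frac1h\int_0^h|u|^2\,dy&=\sup_x\int_0^1|U|^2\,dz\leq C\int\!\!\int_0^1\big(|U|^2+|U||U_x|\big)\,dz\,dx\\
&\leq C\int_{\Omega(t)}\frac{|u|^2+|u||\nabla u|}h\leq C\Lambda^2 .
\end{align*}
Hence
$$\int_{\Omega(t)}|u|^2\frac{|h_{xx}|}h\leq C\Lambda^2\int|h_{xx}|\leq C\Lambda^2 .$$
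The convective term is therefore at most $C\Lambda^2B$. This proves \eqref{R_est} and completes the proof of Proposition \ref{prop_mom}.\qed

\end{document}
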